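\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{conventions}[theorem]{Conventions}

\newcommand{\BP}{\mathbb P}
\newcommand{\BA}{\mathbb A}
\newcommand{\BC}{\mathbb C}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\BZ}{\mathbb Z}
\newcommand{\BG}{\mathbb G}
\newcommand{\OO}{\mathscr O}
\newcommand{\SI}{\mathscr I}
\newcommand{\CP}{\mathcal P}
\newcommand{\CF}{\mathcal F}
\newcommand{\CH}{\mathcal H}
\newcommand{\CS}{\mathcal S}
\newcommand{\CL}{\mathcal L}
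\newcommand{\CD}{\mathcal D}
\newcommand{\red}{\mathrm{red}}
\DeclareMathOperator{\NL}{NL}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Inc}{Inc}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

\title{Murphy's law for the Noether--Lefschetz locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the irreducible components of the Noether--Lefschetz locus $\NL_d$ of smooth surfaces of degree $d$ in $\BP^3$. Given an affine variety $Y$ over a number field $K$, we construct for every large $d$ a component which is stably birational to $Y$, has every singularity type of $Y$, and has field of definition exactly $K$. We deduce that the absolute Galois group of $\BQ$ acts faithfully on the set of components of all degrees. We further prove that every singularity type over $\BQ$, nilpotents included, occurs on the intersection of two components, at a point where both are smooth. The main tool is a deformation theorem for differences of curves: on a surface of large degree, the class $[D_+]-[D_-]$ of two curves without common components stays algebraic along an arc only if both curves deform.
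\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Overview}
For $d\geq 4$, let $U_d$ be the space of smooth surfaces of degree $d$ in $\BP^3$. The \emph{Noether--Lefschetz locus}
\[
\NL_d=\{X\in U_d(\BC)\mid \Pic X\neq \BZ\cdot\OO_X(1)\}
\]
is a countable union of proper closed subvarieties. A \emph{component} of $\NL_d$ is an irreducible closed subvariety of $U_{d,\BC}$ which is maximal among those contained in $\NL_d$. It carries the reduced structure. The codimension of a component lies between $d-3$ and $\binom{d-1}{3}$, see \cite{Green,Voisin88}. The components of maximal codimension are called \emph{general}, and they are dense \cite{CHM}. The others are called \emph{exceptional}. They can be infinite in number \cite{Voisin91}, but they are not Zariski dense \cite{BKU}.

These results concern the size and the distribution of the components. Much less is known about the components as varieties, in particular about the exceptional ones, cf.~\cite[Sec.~1.2]{BKU}. The classical examples consist of the surfaces containing a line, a conic, or an arithmetically Cohen--Macaulay curve of given type. All of these are unirational and defined over $\BQ$. One general constraint is that every component is defined over $\overline\BQ$. This leaves open which singularities, which birational types and which fields of definition can occur.

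We answer the three questions, up to smooth factors for the first and up to stable equivalence for the second: everything which is defined over $\overline\BQ$ does occur. In the terminology of Vakil \cite{Vakil}, the Noether--Lefschetz locus obeys Murphy's law.

\subsection{Main results}
Recall that a \emph{singularity type} is a class of pointed schemes under the equivalence relation generated by smooth morphisms.

\subsubsection{The geometry of one component}

\begin{thm}\label{thm:A}
Let $K\subset\BC$ be a number field and let $Y$ be an affine variety over $K$. For every sufficiently large $d$ there is a component $\Sigma$ of $\NL_d$ with the following properties.
\begin{enumerate}
\item[(1)] A dense open subset of $\Sigma$ admits a smooth surjective morphism to $Y_\BC$. In particular, every singularity type of $Y_\BC$ occurs on $\Sigma$.
\item[(2)] The variety $\Sigma$ is stably birational to $Y_\BC$.
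\item[(3)] The field of definition of $\Sigma\subset U_{d,\BC}$ is $K$, i.e.~its stabiliser in $\Aut(\BC)$ is $\Aut(\BC/K)$.
\item[(4)] A very general surface in $\Sigma$ has Picard number $2$. The codimension of $\Sigma$ is $ed+c$, with $e$ and $c$ independent of $d$.
\end{enumerate}
\end{thm}

The proof is given in Section~\ref{sec:proofA}. By (4), these components are exceptional for large $d$. By (3), the group $\Gal(\overline\BQ/\BQ)$ acts faithfully on the set of all components, cf.~Corollary~\ref{cor:galois}.

\subsubsection{The intersection of two components}
The next result is scheme-theoretic, and it allows arbitrary nilpotents.

\begin{thm}\label{thm:B}
Let $Z$ be a nonempty affine scheme of finite type over $\BQ$. For every sufficiently large $d$ there are two components $\Sigma_+,\Sigma_-$ of $\NL_d$, both defined over $\BQ$, and an open subscheme $T$ of the scheme-theoretic intersection $\Sigma_+\cap\Sigma_-$, such that
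\begin{enumerate}
\item[(1)] $\Sigma_+$ and $\Sigma_-$ are smooth at every point of $T$, and
\item[(2)] there is a smooth surjective morphism $T\to Z$.
\end{enumerate}
\end{thm}

The proof is given in Section~\ref{sec:proofB}.

\subsubsection{Differences of curves}
By semiregularity \cite{Bloch}, a curve of small regularity on a surface of large degree deforms whenever its class stays algebraic. Theorem~\ref{thm:A} rests on an analogue for classes which are not effective.

\begin{thm}\label{thm:C}
Let $S\subset\BP^3_\BC$ be a smooth surface of degree $s$. Let $D_+,D_-$ be nonzero effective divisors on $S$ without common components, whose ideal sheaves in $\BP^3$ are $r$-regular. Assume
\[
s>4(r+D_+\cdot D_-).
\]
Let $\CS\subset\BP^3_{\BC[[t]]}$ be a flat deformation of $S$, and let $\CL$ be a line bundle on $\CS$ restricting to $\OO_S(D_+-D_-)$. Then there are relative effective Cartier divisors $\CD_\pm\subset\CS$ with $\CD_\pm|_S=D_\pm$ and $\CL\cong\OO_\CS(\CD_+-\CD_-)$.
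\end{thm}

The proof is given in Section~\ref{sec:proofC}. The other two theorems are obtained in three steps.
\begin{enumerate}
\item[(a)] Using Mn\"ev's theorem, we encode a given scheme in the intersection pattern of two curves $D_+,D_-\subset\BP^3$, each of which is a disjoint union of lines.
\item[(b)] We place these curves on a smooth surface $S$. Intersection numbers on $S$ are deformation invariant, so the locus where both classes stay algebraic recovers the scheme. By Theorem~\ref{thm:C}, the single class $[D_+]-[D_-]$ recovers its reduction.
\item[(c)] We represent a large twist of each relevant class by a smooth curve $C\subset S$, and pass to the surfaces of much larger degree containing $C$. These fill a component of $\NL_d$.
\end{enumerate}

\subsubsection{Side comment on Theorem~\ref{thm:A}}
The word `component' is sometimes used for any irreducible component of the Hodge locus of one class. In that weaker sense step (b) already produces components. However, the loci in step (b) lie inside the family of surfaces containing a line, so they are not maximal. This is why step (c) is needed.

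Hodge loci also have a natural scheme structure, which can be nonreduced already for combinations of two coplanar lines \cite{Maclean,Dan2}. As in \cite{BKU}, we give each component the reduced structure. Theorem~\ref{thm:A} does not prescribe the nilpotents of the Hodge locus supported on $\Sigma$.

\subsection{Related work}
The components of smallest codimension were classified by Green and Voisin \cite{Green,Voisin88,Voisin89}. Ciliberto--Lopez constructed components of many given codimensions from families of space curves \cite{CL}. Conversely, Otwinowska proved that for large $d$ the surfaces in a component of codimension at most linear in $d$ contain a curve of bounded degree \cite{Otw}. Our components lie in this range. Hodge loci of combinations of two curves have been studied by Maclean, Dan and Movasati \cite{Maclean,Dan2,Mov}, and Dan compared Hodge loci with flag Hilbert schemes in \cite{Dan1}. These papers and \cite{Otw} are the closest predecessors of Theorem~\ref{thm:C}.

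The strategy of carrying Mn\"ev's theorem \cite{Mnev} along a chain of smooth morphisms is due to Vakil \cite{Vakil}. Faithful Galois actions on components of moduli spaces of surfaces of general type were found in \cite{EV,BCG}. For fields of definition of Hodge loci in general, see \cite{KOU}. Step (c) combines the flag scheme technique of Kleppe \cite{Kleppe} with the Noether--Lefschetz theorem with base locus of Lopez and Brevik--Nollet \cite{Lopez,BN}. Its use to produce components goes back to \cite{CHM,CL}.

\subsection{Organisation of contents}
Section~\ref{sec:background} recalls the results that we quote. Section~\ref{sec:lines} treats configurations of lines. In Section~\ref{sec:proofC} we prove Theorem~\ref{thm:C} and apply it to these configurations. Section~\ref{sec:raise} carries out step (c). Sections~\ref{sec:proofA} and~\ref{sec:proofB} contain the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}.

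\begin{conventions}
Parameter schemes are defined over $\BQ$, and their points are complex points unless we say otherwise. Varieties are geometrically integral. We write $H$ for the hyperplane class and $\SI_D\subset\OO_{\BP^3}$ for the ideal sheaf of $D$. We often use that an \'etale morphism which is injective on complex points is an open immersion.

A morphism is a \emph{stably rational fibration} if it is smooth and its fibre over every scheme-theoretic point is a stably rational variety over the residue field. Such morphisms are surjective, and they are closed under composition and base change. An open subscheme of the projectivisation of a vector bundle is an example, provided that it surjects onto the base.
\end{conventions}

\section{Background material}\label{sec:background}

\subsection{The relative Picard scheme}
Let $\CP_d\to U_d$ be the relative Picard scheme of the universal surface \cite{Kleiman}. Its points with values in a complete local $\BC$-algebra with residue field $\BC$ are the pairs consisting of a family of surfaces and a line bundle on it. It is a countable disjoint union of projective $U_d$-schemes. These are unramified, hence finite, because $H^1(X,\OO_X)=0$. The germ of $\CP_d$ at $(X,L)$ is the local Hodge locus of $c_1(L)$.

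The sections $X\mapsto(X,\OO_X(k))$ have open and closed images. The locus $\NL_d$ is the union of the images of all the other irreducible components of $\CP_{d,\BC}$.

\begin{lemma}\label{lem:maximal}
Let $(X,L)$ be a point lying on a unique irreducible component $Q$ of $\CP_{d,\BC}$. Assume that $\Pic X$ is freely generated by $\OO_X(1)$ and $L$. Then the image $\Sigma$ of $Q$ is a component of $\NL_d$, and a very general surface in $\Sigma$ has Picard number $2$.
\end{lemma}

\begin{proof}
We have $\Sigma\subset\NL_d$, since $Q$ is not one of the sections above. Let $\Sigma'\subset\NL_d$ be an irreducible closed subvariety containing $\Sigma$. As $\BC$ is uncountable, $\Sigma'$ lies in the image of an irreducible component $Q'$ of $\CP_{d,\BC}$ other than these sections. Then $Q'$ contains a point $(X,L^b(a))$ with $b\neq0$.

The endomorphism $M\mapsto M^b(a)$ of $\CP_d$ is \'etale. Indeed, along a small extension the obstruction to lifting $M^b(a)$ is $b$ times the obstruction to lifting $M$, and lifts are unique. Therefore
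\[
\dim\Sigma'\leq\dim Q'\leq\dim_{(X,L)}\CP_{d,\BC}=\dim Q=\dim\Sigma,
\]
so $\Sigma'=\Sigma$. The Picard number of a very general member of $\Sigma$ is at most that of $X$, which gives the last claim.
\end{proof}

\subsection{Flag schemes}
Let $\CH(P)$ be the Hilbert scheme of $\BP^3$ with Hilbert polynomial $P$. Let $\CF_d(P)\subset\CH(P)\times U_d$ be the scheme of pairs $(D,X)$ with $D\subset X$. It is projective over $U_d$. On the open subscheme where $D$ is a divisor on $X$ we have the \emph{Abel map} to $\CP_d$, sending $(D,X)$ to $(X,\OO_X(D))$.

The sequence $0\to\OO_{\BP^3}(-d)\to\SI_D\to\OO_X(-D)\to0$ and Serre duality give, for all $j\in\BZ$,
\begin{equation}\label{eq:H1}
H^1(\OO_X(jH-D))\cong H^1(\SI_D(j)),\qquad
H^1(\OO_X(jH+D))\cong H^1(\SI_D(d-4-j))^*.
\end{equation}

\begin{lemma}\label{lem:flag}
Let $D$ be an effective divisor on $X\in U_d$.
\begin{enumerate}
\item[(i)] If $H^1(\OO_X(D))=0$, the Abel map is smooth at $(D,X)$. If moreover $h^0(\OO_X(D))=1$, it is \'etale there.
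\item[(ii)] If $H^1(\SI_D(d))=0$, the projection $\CF_d(P)\to\CH(P)$ is smooth at $(D,X)$. If moreover $h^0(\SI_D(d))=1$, it is \'etale there.
\end{enumerate}
\end{lemma}

\begin{proof}
Sections of a flat family of sheaves lift along small extensions when the closed fibre has no $H^1$. Apply this to the deformations of $\OO_X(D)$ and of $\SI_D(d)$. The two fibres are $|D|$ and an open subset of $|\SI_D(d)|$.
\end{proof}

\subsection{Surfaces through a curve}
A \emph{nodal curve} will be a reduced curve with smooth components and at most nodes as singularities. If $C\subset\BP^3$ is nodal and $\SI_C(d)$ is globally generated, then a general surface of degree $d$ containing $C$ is smooth. Away from $C$ this is Bertini's theorem. Being singular at a given point of $C$ imposes two conditions if the point is smooth, and one condition if it is one of the finitely many nodes.

\begin{theorem}[{\cite{Lopez}, \cite[Thm.~1.1]{BN}}]\label{thm:lopez}
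Let $C\subset\BP^3_\BC$ be a nodal curve, and let $d\geq4$ be such that $\SI_C(d-2)$ is globally generated. The Picard group of a very general surface of degree $d$ containing $C$ is freely generated by $H$ and the components of $C$.
\end{theorem}

\begin{lemma}\label{lem:few}
For every integer $b\geq1$ there is $d_0$ with the following property. Let $X\in U_d$ with $d\geq d_0$. Assume that $\Pic X$ is generated by $H$ and by one or two distinct smooth connected curves $C_i$. Assume that their degrees, genera and regularities are at most $b$, as is $C_1\cdot C_2$ if there are two. Then the $C_i$ are the only integral curves of degree at most $b$ on $X$.
\end{lemma}

\begin{proof}
Let $D$ be another such curve. Some form of degree $b$ vanishes on $C_i$ but not on $D$, so $0\leq C_i\cdot D\leq b^2$. Let $e_i$ and $g_i$ be the degree and genus of $C_i$. We have
\[
H^2=d,\qquad H\cdot C_i=e_i,\qquad C_i^2=2g_i-2-(d-4)e_i.
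\]
Thus the intersection matrix of the generators is $M=d\Delta+M_0$, where $\Delta$ is diagonal with nonzero integer entries and $M_0$ is bounded in terms of $b$. Let $v\neq0$ be an integer vector expressing $D$ in the generators. Then $b^2\geq\|Mv\|_\infty\geq(d-c)\|v\|_\infty$, with $c$ depending only on $b$. This is impossible for $d>b^2+c$.
\end{proof}

\subsection{Mn\"ev's theorem}
An \emph{incidence structure} consists of two nonempty finite sets $I,J$ and a relation between them. Its realisation scheme $\Inc\subset(\BP^2)^I\times(\BP^{2\vee})^J$ parametrises pairwise distinct points $(p_i)$ and pairwise distinct lines $(q_j)$. The condition $p_i\in q_j$ is imposed as an equation for related pairs, and is required to fail for all other pairs.

\begin{theorem}[{\cite{Mnev}, \cite[Thm.~I.14]{Lafforgue}, see also \cite{LV}}]\label{thm:mnev}
Let $Z$ be a nonempty affine scheme of finite type over $\BQ$. There are an incidence structure, an open subscheme $W\subset Z\times\BA^N$ surjecting onto $Z$, and a $\PGL_3$-equivariant isomorphism $\Inc\cong\PGL_3\times W$.
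\end{theorem}

The theorem is often stated for configurations of points with a given matroid. The form above is obtained by labelling all the lines spanned by two of the points.

\section{Auxiliary results on configurations of lines}\label{sec:lines}

Let $\Gamma$ be a finite simple graph with $m$ vertices. Let $R_\Gamma\subset\Gr(2,4)^m$ be the locally closed subscheme of tuples $(\ell_v)$ of pairwise distinct lines such that the Pl\"ucker pairing $\ell_v\wedge\ell_w$ vanishes for adjacent $v,w$, and is invertible for distinct nonadjacent $v,w$.

Over any base, two fibrewise distinct lines have vanishing pairing if and only if they meet along a section. Indeed, view them as rank $2$ subbundles. The map $\ell_v\oplus\ell_w\to\OO^4$ has rank at least $3$ everywhere, so its determinant vanishes exactly when its kernel is a line subbundle.

\subsection{Universality of bipartite configurations}

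\begin{prop}\label{prop:universal}
Let $Z$ be a nonempty affine scheme of finite type over $\BQ$. There is a connected bipartite graph $\Gamma$, with at least one edge and no nontrivial automorphism, which admits a stably rational fibration $R_\Gamma\to Z$.
\end{prop}

\begin{proof}
Take an incidence structure as in Theorem~\ref{thm:mnev}. Let $\Gamma_0$ have vertex set $I\sqcup J\sqcup\{\alpha_1,\alpha_2,\beta_1,\beta_2\}$ and the following edges:
\begin{itemize}
\item the three edges $\alpha_2\beta_1$, $\beta_1\alpha_1$ and $\alpha_1\beta_2$;
\item the edges $i\alpha_1,i\alpha_2$ for $i\in I$, and $j\beta_1,j\beta_2$ for $j\in J$;
\item the edge $ij$ for each related pair.
\end{itemize}
This graph is bipartite, with parts $I\cup\{\beta_1,\beta_2\}$ and $J\cup\{\alpha_1,\alpha_2\}$.

\emph{Step 1: normalising four lines.} Consider a family in $R_{\Gamma_0}$, and denote the four special lines by their labels. Locally on the base, choose generators $e_0,e_1,e_2$ of $\alpha_2\cap\beta_1$, $\beta_1\cap\alpha_1$ and $\alpha_1\cap\beta_2$. Since $\OO^4=\alpha_2\oplus\beta_2$, there is a unique $e_3\in\alpha_2$ with $e_1+e_3\in\beta_2$. If $e_3$ were a multiple of $e_0$ at some point, then $e_1+e_3\in\beta_1\cap\beta_2=0$, and hence $e_1\in\alpha_1\cap\alpha_2=0$, which is absurd. So $e_0,\ldots,e_3$ is a basis, and
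\begin{equation}\label{eq:frame}
\alpha_1=\langle e_1,e_2\rangle,\quad \alpha_2=\langle e_0,e_3\rangle,\quad
\beta_1=\langle e_0,e_1\rangle,\quad \beta_2=\langle e_2,e_1+e_3\rangle.
\end{equation}
Let $R'\subset R_{\Gamma_0}$ be the subscheme where \eqref{eq:frame} holds for the standard basis. We have shown that $\GL_4\times R'\to R_{\Gamma_0}$ is a $\BG_m^3$-torsor, the torus rescaling the three generators.

\emph{Step 2: identifying $R'$.} In any family in $R'$, the lines labelled by $I$ and by $J$ are uniquely of the form
\[
p(x,y)=\langle e_2+xe_1,\ e_3+ye_0\rangle,\qquad
q(u,w)=\langle e_1+ue_0,\ e_1+e_3+we_2\rangle,
\]
respectively. Up to sign, the pairings which do not vanish identically are
\begin{gather*}
p\wedge\beta_1=1,\qquad p\wedge\beta_2=xy,\qquad q\wedge\alpha_1=u,\qquad q\wedge\alpha_2=w,\\
p\wedge p'=(x-x')(y-y'),\qquad q\wedge q'=(u-u')(w-w'),\qquad p\wedge q=uwx-y-u.
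\end{gather*}
Send $p(x,y)$ to the point $(x:y:1)\in\BP^2$, and $q(u,w)$ to the line with coefficients $(uw:-1:-u)$. The second assignment identifies $\{uw\neq0\}$ with the open torus of $\BP^{2\vee}$. The last pairing is the incidence equation, and the others impose open conditions. Hence $R'$ is an open subscheme of $\Inc$.

A planar configuration lies in $R'$ as soon as the following holds. The coordinate triangle avoids all the points and all the pairwise intersections of the lines, and its vertices avoid all the lines and all the joins of two points. This is true after a general projective transformation. So $R'$ meets every $\PGL_3$-orbit, and the composition
\[
\GL_4\times R'\to\Inc\to W\to Z
\]
is smooth and surjective with rational fibres. The torus $\BG_m^3$ acts on $R'$ through diagonal transformations of $\BP^2$. Hence the composition descends to $R_{\Gamma_0}\to Z$. This is a stably rational fibration, since $\BG_m^3$-torsors are Zariski locally trivial.

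\emph{Step 3: removing automorphisms.} Number the vertices of $\Gamma_0$, and attach to the $k$-th one a path with $k$ new vertices. The resulting graph $\Gamma$ is bipartite. Every vertex of $\Gamma_0$ has valency at least $2$ in $\Gamma_0$, so $\Gamma_0$ is what remains of $\Gamma$ after repeatedly deleting leaves. An automorphism of $\Gamma$ thus preserves $\Gamma_0$ and the lengths of the attached paths, and is trivial.

To add a leaf at $v$ is to choose a point of $\ell_v$ and a line through it, different from $\ell_v$ and missing the other lines. These choices form an open subscheme, with nonempty fibres, of a tower of two projectivised vector bundles. So $R_\Gamma\to R_{\Gamma_0}$ is a stably rational fibration.
\end{proof}

\subsection{Surfaces through a configuration}
Let $\Gamma$ be a bipartite graph with $m$ vertices, whose parts are labelled $+$ and $-$. For a point of $R_\Gamma$, let $D_\pm$ be the union of the lines in each part. Each of $D_+$ and $D_-$ is a disjoint union of lines. The curve $D=D_+\cup D_-$ is nodal, as $\Gamma$ has no triangles. The ideal of a union of at most $m$ linear subspaces is $m$-regular \cite{DS}, and this applies to all three curves.

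Fix $s\geq m+3$. Let $B_\Gamma\subset R_\Gamma\times U_s$ be the closed subscheme of pairs $((\ell_v),S)$ with $\ell_v\subset S$ for all $v$.

\begin{lemma}\label{lem:BGamma}
The following statements hold.
\begin{enumerate}
\item[(i)] The projection $B_\Gamma\to R_\Gamma$ is a stably rational fibration.
\item[(ii)] The morphism $B_\Gamma\to\CP_s\times_{U_s}\CP_s$ defined by $(\OO_S(D_+),\OO_S(D_-))$ is \'etale. If $\Gamma$ has no nontrivial automorphism, it is an open immersion.
\end{enumerate}
\end{lemma}

\begin{proof}
Over $R_\Gamma$, consider the vector bundle with fibre $\bigoplus_vH^0(\OO_{\ell_v}(s))$. Agreement at the nodes imposes independent conditions, since each line has fewer than $m$ nodes. It therefore defines a subbundle with fibre $H^0(\OO_D(s))$. Forms of degree $s$ restrict into this subbundle, and they surject onto it because $H^1(\SI_D(s))=0$. So the forms vanishing on all the lines form a subbundle. The scheme $B_\Gamma$ is open in its projectivisation, and it surjects onto $R_\Gamma$ because $D$ is nodal. This proves (i).

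For (ii), we have $H^1(\OO_S(D_\pm))=0$ by \eqref{eq:H1}. Also $h^0(\OO_S(D_\pm))=1$, since $D_\pm$ is a disjoint union of curves of self-intersection $2-s<0$. By Lemma~\ref{lem:flag}(i), an infinitesimal deformation of $S$ and of the two line bundles comes from a unique deformation of the lines inside the surface. If $v,w$ are adjacent, the deformation of $\ell_w$ cuts a relative divisor of degree $1$ on that of $\ell_v$. The two lines thus meet along a section, so the deformation lies in $B_\Gamma$. This proves \'etaleness. The line bundles determine $D_+$ and $D_-$, and the labelling of the lines is unique if $\Gamma$ has no nontrivial automorphism.
\end{proof}

\section{Differences of curves: proof of Theorem~\ref{thm:C}}\label{sec:proofC}

The idea is that almost all sections of small twists of $\OO_S(D_+-D_-)$ and of its dual extend along the arc. Their products form a matrix of rank one whose entries have small degree. Factoring this matrix in the polynomial ring recovers the two curves.

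\subsection{Two lemmas}
We keep the hypotheses of Theorem~\ref{thm:C}, and set
\[
\delta=D_+\cdot D_-,\qquad k=r+\delta,\qquad L=\OO_S(D_+-D_-).
\]
We have $r\geq1$ and $s>4k$, hence $s-4-k\geq r-1$.

\begin{lemma}\label{lem:h1}
We have $h^1(L(k))\leq\delta$ and $h^1(L^{-1}(k))\leq\delta$.
\end{lemma}

\begin{proof}
By symmetry it is enough to treat $L$. Consider the sequence
\[
0\to L(k)\to\OO_S(kH+D_+)\to\OO_{D_-}(kH+D_+)\to0.
\]
The middle term has no $H^1$, by \eqref{eq:H1} and regularity. So $H^1(L(k))$ is the cokernel of the second map on global sections. The equation of $D_+$ gives an injection $\OO_{D_-}(k)\to\OO_{D_-}(kH+D_+)$ with cokernel of length $\delta$. All sections of this subsheaf are in the image, because $H^1(\SI_{D_-}(k))=0$.
\end{proof}

\begin{lemma}\label{lem:pencil}
Let $D$ be one of $D_\pm$, and let $V\subset H^0(\SI_D(k))$ be a subspace of codimension at most $\delta$. Then $V$ contains two coprime forms whose divisors on $S$ have greatest common divisor $D$.
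\end{lemma}

\begin{proof}
As $k<s$, we can view $V$ as a space of sections of $\OO_S(kH-D)$. Let $E\subset S$ be an integral curve, possibly a component of $D$. Since $\SI_D(r)$ is globally generated, some $f\in H^0(\SI_D(r))$ is nonzero on $E$ as a section of $\OO_S(rH-D)$. Choose linear forms $z_0,z_1$ whose ratio is nonconstant on $E$. The $\delta+1$ sections $fz_0^iz_1^{\delta-i}$ of $\OO_S(kH-D)$ are linearly independent on $E$, and their span meets $V$ nontrivially. Hence $V\neq0$ and $V$ has no fixed curve. Two general members $f_1,f_2$ then satisfy $\gcd(\dv f_1,\dv f_2)=D$.

Suppose that they have a common factor $\varphi$ of positive degree. Then $\dv\varphi\leq D$, so the ideal of $D$ is contained in $(\varphi,F)$, where $F$ is the equation of $S$. As $r<s$, every element of $H^0(\SI_D(r))$ is divisible by $\varphi$. This contradicts global generation.
\end{proof}

\subsection{Finishing the proof of Theorem~\ref{thm:C}}
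The cokernel of $H^0(\CS,\CL(k))\to H^0(S,L(k))$ is the kernel of $t$ on the finitely generated $\BC[[t]]$-module $M=H^1(\CS,\CL(k))$. Its dimension is at most
\[
\dim M/tM\leq h^1(L(k))\leq\delta.
\]
The same holds for $\CL^{-1}(k)$.

Let $\rho_0$ be a rational section of $L$ with divisor $D_+-D_-$. The forms $f\in H^0(\SI_{D_-}(k))$ for which $\rho_0f$ extends to $\CS$ form a subspace of codimension at most $\delta$. Choose $f_1,f_2$ in it as in Lemma~\ref{lem:pencil}, and extend $\rho_0f_i$ to $a_i\in H^0(\CL(k))$. In the same way, choose coprime forms $g_1,g_2\in H^0(\SI_{D_+}(k))$ such that $\rho_0^{-1}g_j$ extends to $b_j\in H^0(\CL^{-1}(k))$.

Set $A=\BC[[t]][x_0,\ldots,x_3]$. Restriction $A_n\to H^0(\OO_\CS(n))$ is bijective for $n<s$. Since $4k<s$, the products $a_ib_j$ are restrictions of forms $h_{ij}\in A_{2k}$, and
\[
h_{11}h_{22}=h_{12}h_{21}\ \text{ in }A,\qquad h_{ij}\equiv f_ig_j\pmod t.
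\]
The ring $A$ is factorial. Hence $h_{ij}=F_iG_j$ for some homogeneous $F_i,G_j\in A$: take $G_1=\gcd(h_{11},h_{21})$ and $F_i=h_{i1}/G_1$. Modulo $t$ we have $F_1f_2\equiv F_2f_1$. By coprimality, $F_i\equiv cf_i$ for a polynomial $c$. Similarly $G_j\equiv c'g_j$, and $cc'=1$. After rescaling, we may assume $F_i\equiv f_i$.

On the regular integral scheme $\CS$, consider the rational section
\[
\rho=\frac{a_1}{F_1}=\frac{a_2}{F_2}=\frac{G_1}{b_1}
\]
of $\CL$. It restricts to $\rho_0$ on $S$. Write $\dv\rho=\CD_+-\CD_-$, with $\CD_\pm$ effective and without common components. Neither contains $S$, so both are relative Cartier divisors. Since $F_i\rho$ is regular, we have $\CD_-\leq\dv F_i$ for $i=1,2$. Therefore
\[
\CD_-|_S\leq\gcd(\dv f_1,\dv f_2)=D_-.
\]
On the other hand, $\CD_+|_S-\CD_-|_S=D_+-D_-$. As $D_+$ and $D_-$ have no common components, this gives $\CD_-|_S\geq D_-$. So $\CD_-|_S=D_-$, and then $\CD_+|_S=D_+$. \qed

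\subsection{Application to configurations of lines}

\begin{prop}\label{prop:oneclass}
Let $\Gamma$ be a bipartite graph with $m$ vertices, $\delta\geq1$ edges and no nontrivial automorphism. Assume that $R_\Gamma$ is reduced and that $s>4(m+\delta)$. Then the line bundle $\OO_S(D_+-D_-)$ defines an open immersion
\[
\phi\colon B_\Gamma\to(\CP_s)_\red.
\]
\end{prop}

\begin{proof}
The scheme $B_\Gamma$ is reduced by Lemma~\ref{lem:BGamma}(i), so $\phi$ is defined. A line $\ell\subset D_+$ satisfies $\ell\cdot(D_+-D_-)\leq2-s<-m$. Any other line on $S$ satisfies $\ell\cdot(D_+-D_-)\geq-m$. So the class $[D_+]-[D_-]$ determines $D_+$, and likewise $D_-$. Thus $\phi$ is injective on points.

Let $b\in B_\Gamma$. The morphism $B_\Gamma\to U_s$ is unramified by Lemma~\ref{lem:BGamma}(ii). Hence the map of complete local $\BC$-algebras $\widehat\OO_{\CP_s,\phi(b)}\to\widehat\OO_{B_\Gamma,b}$ is surjective. By Theorem~\ref{thm:C}, both $\OO_S(D_+)$ and $\OO_S(D_-)$ extend along any arc $\Spec\BC[[t]]\to\CP_s$ centred at $\phi(b)$, and their difference is the given line bundle. By Lemma~\ref{lem:BGamma}(ii), the arc lifts to $B_\Gamma$. An element of the kernel therefore vanishes along every arc, and so it is nilpotent. It follows that $\phi$ is \'etale.
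\end{proof}

\section{From Hodge loci to components}\label{sec:raise}

\begin{definition}
A nonempty open subscheme $B\subset\CP_s$ of finite type is \emph{admissible} if $L\cdot H$ and $L^2$ are constant on $B$, and $L(-s)$ is very ample for all $(S,L)\in B$. We call $e=L\cdot H$ the \emph{degree} of $B$.
\end{definition}

Twisting by $\OO(n)$ is an automorphism of $\CP_s$, so the ampleness condition can always be achieved by taking $n$ large.

\subsection{One class}
Let $B$ be admissible, and let $P$ be the Hilbert polynomial of the curves in $|L|$. Let $G(B)\subset\CF_s(P)$ be the open subscheme of pairs $(C,S)$ such that $C$ is a smooth curve and $(S,\OO_S(C))\in B$. Such a curve is connected. Kodaira vanishing gives
\[
H^1(L)=0,\qquad H^0(L^{-1}(s))=H^1(L^{-1}(s))=0.
\]
By Lemma~\ref{lem:flag}(i) and Bertini's theorem, $G(B)\to B$ is smooth and surjective, with geometric fibres open in the systems $|L|$. We also get $h^0(\SI_C(s))=1$ and $h^1(\SI_C(s))=0$. By Lemma~\ref{lem:flag}(ii), the projection
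\begin{equation}\label{eq:open}
G(B)\to\CH(P)
\end{equation}
is an open immersion.

Let $\widetilde N_d(B)\subset\CF_d(P)$ be the preimage of $G(B)$. Let $\Omega_d(P)\subset U_d$ be the set of points over which the fibre of $\CF_d(P)$ is empty or a single reduced point. Since $\CF_d(P)\to U_d$ is projective, this set is open and the morphism is a closed immersion over it. Thus
\[
N_d(B)=\widetilde N_d(B)\times_{U_d}\Omega_d(P)
\]
is a locally closed subscheme of $U_d$.

\begin{prop}\label{prop:one}
For all sufficiently large $d$, the following statements hold.
\begin{enumerate}
\item[(i)] The morphism $N_d(B)\to G(B)$ is a stably rational fibration of relative dimension $\dim U_d-P(d)$.
\item[(ii)] The closure of each irreducible component of $N_d(B)_\BC$ is a component of $\NL_d$, whose very general member has Picard number $2$.
\end{enumerate}
\end{prop}

\begin{proof}
The curves in $G(B)$ have bounded regularity. For large $d$, the scheme $\widetilde N_d(B)$ is therefore open in the projectivisation of a vector bundle on $G(B)$ with fibres $H^0(\SI_C(d))$. At each point $(C,X)$ we have $H^1(\OO_X(C))=0$ by \eqref{eq:H1}, and $C^2<0$ on $X$ by adjunction. By Lemma~\ref{lem:flag}(i), the Abel map $\widetilde N_d(B)\to\CP_d$ is an open immersion.

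Given $(C,S)\in G(B)$, take $X\supset C$ as in Theorem~\ref{thm:lopez}. By Lemma~\ref{lem:few}, the only effective divisor of degree $e$ on $X$ is $C$. Any subscheme of $X$ with Hilbert polynomial $P$ thus contains $C$, and so equals $C$. The tangent space to the fibre of $\CF_d(P)$ at this point is $H^0(\OO_C(C))=0$. Hence $X\in\Omega_d(P)$. So $N_d(B)\to G(B)$ is surjective, which proves (i).

By (i), an irreducible component $N'$ of $N_d(B)_\BC$ is the preimage of an irreducible component of $G(B)_\BC$. Choose $(C,S)$ on this component and on no other, and take $X$ as above. Then $(X,\OO_X(C))$ lies on a unique irreducible component of $\CP_{d,\BC}$, namely the closure of $N'$. Now (ii) follows from Lemma~\ref{lem:maximal}.
\end{proof}

\subsection{Two classes}

\begin{prop}\label{prop:two}
Let $B_1,B_2\subset\CP_s$ be admissible, of degrees $e_1<e_2<2e_1$. For all sufficiently large $d$, an open subscheme of $N_d(B_1)\cap N_d(B_2)$ admits a smooth surjective morphism to $B_1\times_{U_s}B_2$.
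\end{prop}

\begin{proof}
Let $G\subset G(B_1)\times_{U_s}G(B_2)$ be the open subscheme of triples $(C_1,C_2,S)$ where the two curves meet transversally. It is smooth over $B_1\times_{U_s}B_2$, and surjective by Bertini's theorem. Let $\widetilde T\subset G\times U_d$ be the scheme of quadruples $(C_1,C_2,S,X)$ such that $X$ contains the divisor $C_1+C_2$ of $S$. For large $d$ it is smooth over $G$, by Lemma~\ref{lem:flag}(ii). We claim that forgetting $S$ gives an open immersion
\begin{equation}\label{eq:forget}
\widetilde T\to\widetilde N_d(B_1)\times_{U_d}\widetilde N_d(B_2).
\end{equation}

This morphism is injective on points, since $C_1$ determines $S$. To prove that it is \'etale, fix a point of $\widetilde T$. Let $C_1',C_2'\subset X'$ be a deformation of its image over an Artinian local $\BC$-algebra. By \eqref{eq:open}, there is a unique deformation $S'$ of $S$ containing $C_1'$. We must show that $S'$ contains $C_2'$, and that $X'$ contains the divisor $C_1'+C_2'$ of $S'$.

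The curve $C_1'$ is a relative Cartier divisor on $X'$. So $E'=C_1'\cap C_2'$ is a relative Cartier divisor on $C_2'$, of degree $\#(C_1\cap C_2)$. The equation of $S'$ vanishes on $E'$, and thus restricts to a section of $\OO_{C_2'}(s)(-E')$. The degree of this line bundle, computed on $S$, is $-(C_1-sH)\cdot C_2$. This is negative because $C_1-sH$ is ample. So the section vanishes, and $C_2'\subset S'$.

Let $u_1,u_2$ be local equations of the two curves on $S'$ at a common point. They form a regular sequence on $S$, hence on $S'$ by flatness. Thus $(u_1)\cap(u_2)=(u_1u_2)$, and $X'$ contains $C_1'+C_2'$. This proves the claim.

Let $P_i$ be the Hilbert polynomial of $C_i$, and let $T\subset\widetilde T$ be the preimage of $\Omega_d(P_1)\cap\Omega_d(P_2)$. By \eqref{eq:forget}, it is open in $N_d(B_1)\cap N_d(B_2)$. It remains to prove that $T\to G$ is surjective. Given a point of $G$, take $X\supset C_1\cup C_2$ as in Theorem~\ref{thm:lopez}. By Lemma~\ref{lem:few}, every effective divisor of degree at most $e_2$ on $X$ is supported on $C_1\cup C_2$. Since $e_1<e_2<2e_1$, the only one of degree $e_i$ is $C_i$. As in the previous proof, it follows that $X\in\Omega_d(P_i)$ for $i=1,2$.
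\end{proof}

\section{Proof of Theorem~\ref{thm:A}}\label{sec:proofA}

Let $Z$ be the scheme $Y$, viewed over $\BQ$. It is reduced, and $Z_\BC=\coprod_\sigma Y_\sigma$, where $\sigma$ runs over the embeddings of $K$ in $\BC$. Let $\iota$ be the given embedding, so that $Y_\iota=Y_\BC$.

Take $\Gamma$ as in Proposition~\ref{prop:universal}. Then $R_\Gamma$ is reduced. Take $s$ as in Proposition~\ref{prop:oneclass}. For large $n$, the line bundle $\OO_S(nH+D_+-D_-)$ identifies $B_\Gamma$ with the reduction of an admissible open subscheme $B\subset\CP_s$. Let $d$ be large, and set $N=N_d(B)_\red$. Reduction commutes with smooth base change, so we obtain smooth morphisms of $\BQ$-schemes
\[
N\to G(B)_\red\to B_\red=B_\Gamma\to R_\Gamma\to Z.
\]
Each of them is a stably rational fibration. For the first, third and fourth, this follows from Proposition~\ref{prop:one}(i), Lemma~\ref{lem:BGamma}(i) and Proposition~\ref{prop:universal}. For the second, the divisors $D_\pm$ are defined in the universal family over $B_\Gamma$. So the fibre over any scheme-theoretic point is a nonempty open subset of a projective space over the residue field.

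The irreducible components of $N_\BC$ are therefore the preimages $N_\sigma$ of the $Y_\sigma$. By Proposition~\ref{prop:one}(ii), the closure $\Sigma_\sigma$ of $N_\sigma$ is a component of $\NL_d$, whose very general member has Picard number $2$. Since $N$ is locally closed in $U_d$, each $N_\sigma$ is open in $\Sigma_\sigma$, and the $\Sigma_\sigma$ are pairwise distinct.

Set $\Sigma=\Sigma_\iota$. The stably rational fibration $N_\iota\to Y_\BC$ proves (1) and (2). An element $\tau\in\Aut(\BC)$ sends $\Sigma_\iota$ to $\Sigma_{\tau\circ\iota}$, which proves (3). By Proposition~\ref{prop:one}(i), the codimension of $\Sigma$ is $P(d)-\dim G(B)$, where $P$ is linear and $G(B)$ does not depend on $d$. This completes the proof of (4). \qed

\begin{corollary}\label{cor:galois}
Every nontrivial element of $\Gal(\overline\BQ/\BQ)$ moves some component of $\NL_d$, for all sufficiently large $d$. Moreover, for every $M\geq1$ and all sufficiently large $d$, there are $M$ distinct components of $\NL_d$ whose very general members have isomorphic polarised Picard lattices.
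\end{corollary}

\begin{proof}
Apply Theorem~\ref{thm:A}(3) to $Y=\Spec K$. For the first claim, take $K$ generated by an algebraic number moved by the given element. For the second, take $K$ of degree $M$. Then $\Sigma$ has $M$ conjugates, and conjugate surfaces have isomorphic polarised Picard lattices.
\end{proof}

\section{Proof of Theorem~\ref{thm:B}}\label{sec:proofB}

Take $\Gamma$ as in Proposition~\ref{prop:universal}, with parts of sizes $m_+$ and $m_-$, and fix $s\geq m_++m_-+3$. Let $\Gamma_\pm$ be the edgeless graphs on the two parts. The scheme $R_{\Gamma_\pm}$ is open in a power of $\Gr(2,4)$. By Lemma~\ref{lem:BGamma}(i), $B_{\Gamma_\pm}$ is a smooth variety.

Set $n_+=n$ and $n_-=n+1$. Apply Lemma~\ref{lem:BGamma}(ii) to $\Gamma_\pm$, with one part empty. It shows that the line bundle $\OO_S(n_\pm H+D_\pm)$ defines an \'etale morphism $B_{\Gamma_\pm}\to\CP_s$. Its image $B_\pm$ is an open subscheme and a smooth variety. For large $n$ both $B_+$ and $B_-$ are admissible, and their degrees $e_\pm=n_\pm s+m_\pm$ satisfy $e_+<e_-<2e_+$.

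Let $d$ be large. By Proposition~\ref{prop:one}, $N_d(B_\pm)$ is a smooth variety over $\BQ$, and its closure $\Sigma_\pm$ is a component of $\NL_d$. As $N_d(B_\pm)$ is locally closed in $U_d$, it is open in $\Sigma_\pm$. Therefore $N_d(B_+)\cap N_d(B_-)$ is an open subscheme of $\Sigma_+\cap\Sigma_-$, along which both components are smooth.

By Proposition~\ref{prop:two}, an open subscheme of this intersection maps smoothly onto $B_+\times_{U_s}B_-$. By Lemma~\ref{lem:BGamma}(ii), the fibre product contains $B_\Gamma$ as an open subscheme. Let $T$ be the preimage of $B_\Gamma$. The composition
\[
T\to B_\Gamma\to R_\Gamma\to Z
\]
is smooth and surjective, by Lemma~\ref{lem:BGamma}(i) and Proposition~\ref{prop:universal}. \qed

\end{document}
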